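\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathbb G}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cX}{\mathcal X}
\newcommand{\dn}{\mathfrak n}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\La}{L_{\cP}^{\mathrm{alg}}}
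\newcommand{\Ld}{L_{\cP}^{\mathrm{def}}}

\title[Exceptional zeros along the Heegner line]{Anticyclotomic $p$-adic $L$-functions and\\ Exceptional Zeros along the Heegner Line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be a modular elliptic curve without complex multiplication over a totally real field, with an ordinary anticyclotomic $\Z_p$-tower of Heegner points. After a totally real multiquadratic base change of degree $d$, unramified at $p$ and at the bad primes, the $d$-variable anticyclotomic $p$-adic $L$-function vanishes along a whole line of characters. We prove that the algebraic $p$-adic $L$-function vanishes there to order exactly $d$, the generic Mordell--Weil rank. This holds for every such base change of degree $d\geq128$, and for all but at most $11$ of degree $2$. Equivalently, the $\Lambda$-adic height pairing of rank $d$ is non-degenerate. The proof combines $p$-adic transcendence with the Galois symmetries of the height matrix.
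\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $A$ be a modular elliptic curve of conductor $\dn$ over a totally real field $F$, and let $p$ be an odd prime. The $p$-adic versions of the Birch and Swinnerton-Dyer conjecture make two predictions. The first expresses a certain Taylor coefficient of a $p$-adic $L$-function as a multiple of a $p$-adic regulator. The second says that this regulator is non-zero, so that the order of vanishing is known. Much is known about the first. The second is a transcendence problem, and it is the subject of this paper.

Let $K/F$ be a totally imaginary quadratic extension and let $\cP\mid p$ be a prime of $F$ with $F_\cP=\Q_p$. Write $K_\infty=\bigcup_nK_n$ for the anticyclotomic $\Z_p$-extension of $K$ unramified outside $\cP$. We work under the following hypotheses.

\begin{assumption}\label{hyp}
The curve $A$ has no complex multiplication. Its reduction is good ordinary or multiplicative at $\cP$, and good ordinary at the other primes above $p$. The conductor $\dn$ is prime to the discriminant $d_{K/F}$. Finally, we are in the \emph{indefinite case}: the integer
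\[
[F:\Q]+\#\{\cQ\neq\cP:\ \cQ\text{ is inert in }K\text{ and }\ord_\cQ(\dn)\text{ is odd}\}
\]
is odd.
\end{assumption}

Call a finite extension $F'/F$ \emph{admissible} if it is a compositum of totally real quadratic extensions, unramified at the primes dividing $p\,\dn\,d_{K/F}$. We allow $F'=F$. Put $d=[F':F]$, $K'=F'K$ and $K'_n=F'K_n$. The field $K'$ has an anticyclotomic extension with Galois group $\cG\simeq\Z_p^d$, unramified outside $\cP$. The characters of $\cG$ that factor through $\Gal(K'_\infty/K')$ form a one-parameter family, which we call the \emph{Heegner line}. It is cut out by the ideal
\[
\cJ=\ker\big(\Lambda\longrightarrow\Z_p[[\Gal(K'_\infty/K')]]\big),\qquad\Lambda=\Z_p[[\cG]].
\]

If $d>1$, a finite order character $\chi$ on this line, of large conductor, has root number $+1$ over $K'$. Its Euler factor at $\cP$ does not vanish either. Nevertheless
\begin{equation}\label{artin}
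L(A/K',\chi,s)=\prod_\psi L(A^\psi/K,\chi,s),
\end{equation}
where $\psi$ runs over the characters of $\Gal(F'/F)$, and each factor has sign $-1$. By the theorems of Cornut--Vatsal and Nekov\'a\v r, the $\chi$-part of the Mordell--Weil group has dimension exactly $d$. Thus there is an exceptional zero along the entire Heegner line. Its existence is a formal consequence of \eqref{artin}, and we claim no novelty for it. The problem is to find its order. The expected answer is the generic rank $d$, and it amounts to the non-vanishing of a $d\times d$ determinant of $\Lambda$-adic heights.

Here is the earlier work closest to this question.
\begin{itemize}
\item For exceptional zeros at a single character, the derivative is given by an $\mathcal L$-invariant. This is due to Greenberg--Stevens \cite{GS} and Spie{\ss} \cite{Spi} in the cyclotomic setting. In the anticyclotomic setting it is due to Bertolini--Darmon \cite{BD99} and Castella \cite{Cas} over $\Q$, and to Molina \cite{Mol} and Bergunde--Gehrmann \cite{BG} over totally real fields. To deduce that the zero is simple one needs the transcendence of the Tate period \cite{BDGP}. The several-variable framework of \cite{Mol} is our starting point.

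\item For $F=\Q$ and $d=1$, the only direction transverse to the Heegner line is the cyclotomic one. Mazur and Rubin \cite{MR} conjectured that the corresponding $\Lambda$-adic height is non-zero. Howard \cite{How} and Disegni \cite{Dis} related it to the derivative of a $p$-adic $L$-function. With complex multiplication, generic non-vanishing was proved by Rubin \cite[Appendix]{AH}, using a theorem of Bertrand \cite{Ber}, and by Burungale--Disegni \cite{BuD}. Without complex multiplication, the non-vanishing of heights usually appears as a hypothesis, for instance in \cite{KL}.

\item In higher rank, Bertolini and Darmon \cite{BD95,BD96} conjectured that anticyclotomic heights are as non-degenerate as their symmetries allow. This is the counterpart of Schneider's conjecture \cite{Sch}. Recent applications of transcendence to Heegner points, such as \cite{BSW}, concern $p$-adic logarithms rather than heights.
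\end{itemize}

Let $\La(A/K')\in\Lambda$ be the algebraic anticyclotomic $p$-adic $L$-function, that is, a generator of the characteristic ideal of the Selmer module (see \S\ref{Sel}). Our main result is the following.

\begin{theorem}\label{intro}
For every admissible $F'/F$ of degree $d$ we have $\La(A/K')\in\cJ^d$. Moreover
\[
\La(A/K')\notin\cJ^{d+1}
\]
for every admissible $F'$ with $d\geq128$, and for all but at most $11$ admissible $F'$ with $d=2$.
\end{theorem}

Theorem \ref{main} also treats the intermediate degrees. Nothing is assumed about the rank of $A(K)$, the residual representation, Tamagawa numbers or Tate--Shafarevich groups. In terms of points, the result has the following consequence.

\begin{corollary}\label{cor1}
Suppose that $\La(A/K')\notin\cJ^{d+1}$, for example that $d\geq128$. Then $K'$ has an anticyclotomic $\Z_p$-extension whose $p$-adic height pairing on the infinite-dimensional space $A(K'_\infty)\otimes\Q_p$ has finite-dimensional radical.
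\end{corollary}

The theorem has two limitations. First, the method says nothing about the cyclotomic height alone. It proves the analogue of the Mazur--Rubin conjecture after any large admissible base change (Remark \ref{cyc}), but neither that conjecture itself nor Schneider's. Second, it concerns the algebraic $p$-adic $L$-function. To pass to the analytic function of \cite{Mol} one needs a divisibility from the main conjecture (Corollary \ref{cor2}).

\subsection*{Outline of the proof}
Fix a character $\chi$ of large order on the Heegner line. Each twist $A^\psi$ contributes one Heegner point to the $\chi$-part of the Mordell--Weil group. The variables $T_\delta$ of $\Lambda$ are also indexed by the characters $\delta$ of $\Gal(F'/F)$. By Galois equivariance, the height in the direction $\delta$ pairs $\psi$ only with $\psi\delta$. In \S\ref{Sel} we show that the class of $\La(A/K')$ in $\cJ^d/\cJ^{d+1}$ specializes at $\chi$ to a non-zero multiple of
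\[
\Reg(\chi)=\det\big(c(\psi,\psi')\,T_{\psi\psi'}\big)_{\psi,\psi'},
\]
where $c(\psi,\psi')$ is the height pairing of two Heegner points.

We cannot show that any particular entry is non-zero. Instead we bound the number of zeros in a row. The entries of a row come from $d$ different $\Z_p$-extensions. Modulo logarithms of algebraic numbers, however, all of them are given by one local pairing, which we construct in \S\ref{Loc}. Each zero therefore puts new algebraic points on a fixed analytic subgroup of a fixed semi-abelian variety. The idea of studying $p$-adic heights on such varieties is Bertrand's \cite{Ber}. The dimension of the variety grows with the order of $\chi$, but so does the number of conjugate Heegner points, at the same rate. A theorem of six exponentials type then allows at most $12$ zeros in each row, whatever $d$ and $\chi$ are (Theorem \ref{row}).

Finally, we show in Appendix 2 that a determinant of this shape cannot vanish when $d\geq128$. Two well chosen directions $\delta$ split the matrix into blocks of size $4$, in which no cancellation is possible.

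\subsection{Notation}
We regard all number fields as subfields of $\bar\Q$. We fix embeddings $\bar\Q\subset\C$ and $\bar\Q\subset\bar\Q_p$, the second inducing $\cP$ on $F$. Let $\log_p$ be the logarithm with $\log_p(p)=0$, and put
\[
\LL=\log_p(\bar\Q^\times)\subset\bar\Q_p .
\]
This is a $\Q$-vector space. The kernel of $\log_p$ consists of algebraic numbers, so $z\in\bar\Q_p^\times$ is algebraic if and only if $\log_p(z)\in\LL$.

We write $\varepsilon$ for the quadratic character of $K/F$. Given an admissible $F'$, we put $\Delta=\Gal(F'/F)$ and let $\hat\Delta$ be its character group. The group $D_n=\Gal(K_n/F)$ is dihedral, generated by an element $\gamma$ of order $p^n$ and an involution $\tau$. Since $p$ is odd and $F'$ is totally real, $F'\cap K_n=F$. Hence
\[
\Gal(K'_n/F)=D_n\times\Delta .
\]

\section{Characters and Iwasawa algebras}

\subsection{Anticyclotomic logarithms}
For $\delta\in\hat\Delta$, let $K_\delta\subset K'$ be the totally imaginary quadratic extension of $F$ with character $\delta\varepsilon$. Thus $K_1=K$ in this notation, which we use only in this section. For an idele $x$ of $K_\delta$, let $x_\cP\in\bar\Q_p^\times$ be its component at our fixed embedding, and let $\bar x$ be its conjugate over $F$.

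\begin{lemma}\label{ell}
There is a unique continuous idele class character $\ell_\delta$ of $K_\delta$, with values in $\bar\Q_p$, such that $\ell_\delta(x)=\log_p(x_\cP/\bar x_\cP)$ for every unit idele $x$. Its values span a $\Q_p$-line, and
\[
\ell_\delta(x)\equiv\log_p(x_\cP/\bar x_\cP)\pmod\LL
\]
for every idele $x$.
\end{lemma}

\begin{proof}
If $u$ is a global unit, then $u/\bar u$ is a root of unity. So the formula defines a character of the image of the unit ideles in the idele class group. Its values lie in $\Q_p$ if $\cP$ splits in $K_\delta$, and in the trace zero line of $K_{\delta,\cP}$ otherwise. That image is open of finite index, so the character extends uniquely.

Any idele satisfies $x^h=\alpha u$ for some $h\geq1$, some $\alpha\in K_\delta^\times$ and some unit idele $u$. Then $h\ell_\delta(x)=h\log_p(x_\cP/\bar x_\cP)-\log_p(\alpha/\bar\alpha)$.
\end{proof}

\subsection{Order of vanishing along the Heegner line}
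The character $\ell_\delta$ cuts out the anticyclotomic $\Z_p$-extension of $K_\delta$ unramified outside $\cP$. Let $\cG_\delta\simeq\Z_p$ be the Galois group over $K'$ of its compositum with $K'$. The group $\Gal(K'/F)$ acts on $\cG_\delta$ through $\delta\varepsilon$, and these characters are distinct modulo $p$. Therefore the compositum of all these extensions has Galois group
\[
\cG=\prod_{\delta\in\hat\Delta}\cG_\delta\simeq\Z_p^d .
\]
Choose generators $g_\delta\in\cG_\delta$ and put $T_\delta=g_\delta-1$. We also regard $\ell_\delta$ as a character of $\cG$. We have
\[
\Lambda=\Z_p[[T_\delta:\delta\in\hat\Delta]],\qquad\cJ=(T_\delta:\delta\neq1),\qquad\Lambda/\cJ=\Z_p[[T_1]].
\]
The quotient $\cJ^m/\cJ^{m+1}$ is the free $\Z_p[[T_1]]$-module of forms of degree $m$ in the variables $T_\delta$, $\delta\neq1$. For $\mu\in\cJ^m$ we write $\nabla^m\mu$ for its class there. For a character $\chi$ of $\cG_1=\Gal(K'_\infty/K')$, we write $\nabla^m\mu(\chi)$ for the form obtained by evaluating the coefficients at $\chi$. If $\nabla^m\mu\neq0$, then $\nabla^m\mu(\chi)\neq0$ for all but finitely many $\chi$, by Weierstrass preparation.

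\section{Local theory}\label{Loc}

\subsection{The canonical trivialization}
Identify $A$ with its dual, and let $\cB$ be the Poincar\'e biextension of $A\times A$ by $\G_m$. For a point $P$ of $A$, the restriction of $\cB$ to $\{P\}\times A$ is the extension of $A$ by $\G_m$ with class $P$.

Let $\hat A$ be the formal group of $A$ at $\cP$. It is of multiplicative type. By Mazur--Tate \cite[\S1.5, \S5.11]{MT}, the formal completion of $\cB$ over $\hat A\times\hat A$ has a unique trivialization as a biextension. Thus, for $P,Q\in A(\bar\Q_p)$ in the kernel of reduction, there is a canonical point
\[
s(P,Q)\in\cB(\bar\Q_p)
\]
above $(P,Q)$. It is given by power series, and it is additive in each variable for the corresponding group law of $\cB$.

\begin{definition}
Let $P,Q\in A(\bar\Q)$ lie in the kernel of reduction. Choose $e\in\cB(\bar\Q)$ above $(P,Q)$, and put
\[
b(P,Q)=\log_p\big(e/s(P,Q)\big)\in\bar\Q_p/\LL .
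\]
\end{definition}

This class does not depend on $e$, and it is additive in each variable. Every point has a multiple in the kernel of reduction, so $b$ extends to a $\Q$-bilinear pairing on $A(\bar\Q)\otimes\Q$. Note that $b(P,Q)=0$ exactly when $s(P,Q)$ is an algebraic point.

\subsection{Orthogonal subspaces}
The next statement follows from the ultrametric form of Waldschmidt's algebraic subgroup theorem \cite{Wal}. We give a direct proof in Appendix 1.

\begin{theorem}\label{trans}
Let $g\geq1$, and let $X,Y\subset A(\bar\Q)^g\otimes\Q$ be finite-dimensional subspaces with $a=\dim Y\geq1$. Assume that
\[
\sum_{j=1}^gb(y_j,x_j)=0\qquad\text{for all }y\in Y,\ x\in X.
\]
Then there is a non-zero $(m_1,\dots,m_g)\in\Z^g$ such that
\[
\dim_\Q\{m_1x_1+\dots+m_gx_g:\ x\in X\}\leq\frac{2g(g+a)}{a}.
\]
\end{theorem}

\section{Heegner points and $p$-adic heights}

\subsection{Mordell--Weil groups along the Heegner line}
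Let $F'$ be admissible. If $\psi\in\hat\Delta$ has conductor $\mathfrak f$, then the twist $A^\psi$ has conductor $\dn\mathfrak f^2$. So $(A^\psi,K)$ again satisfies Assumption \ref{hyp}.

\begin{theorem}[Cornut--Vatsal, Nekov\'a\v r]\label{CVN}
For all sufficiently large $n$, every $\psi\in\hat\Delta$ and every character $\chi$ of $\Gal(K_n/K)$ of order $p^n$, the $\chi$-part of $A^\psi(K_n)\otimes\C$ has dimension one, and the $\chi$-part of the Tate--Shafarevich group of $A^\psi/K_n$ is finite.
\end{theorem}

\begin{proof}
Apply \cite[Theorem 4.1]{CV} to the trivial character of the torsion subgroup of the ring class tower. For $n$ large it gives a character $\chi$ of order $p^n$ and a Heegner point on $A^\psi$ with non-zero $\chi$-component. All characters of order $p^n$ are conjugate over $\Q$, so each of them has this property. Both assertions now follow from \cite[Theorem 3.2]{Nek07}, since $A$ has no complex multiplication.
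\end{proof}

We say that $n\geq1$ is \emph{good} for $F'$ if the conclusion of Theorem \ref{CVN} holds, and the characters of $\cG_1$ of order $p^n$ are ramified at all primes above $\cP$. All large $n$ are good. Fix a good $n$ for the rest of this section, and put $M=K'_n$. For $\psi\in\hat\Delta$ let
\[
W_\psi=\{P\in A(M)\otimes\Q:\ \Phi_{p^n}(\gamma)P=0,\ \ \rho P=\psi(\rho)P\text{ for all }\rho\in\Delta\},
\]
where $\Phi_{p^n}$ is the cyclotomic polynomial. Let a primitive $p^n$-th root of unity $\zeta$ act as $\gamma$. Then $W_\psi$ is a line over $\Q(\zeta)$, and $\tau$ acts on it conjugate-linearly. Multiplication by $\zeta-\zeta^{-1}$ exchanges the two eigenspaces $W_\psi^\pm$ of $\tau$. Hence
\begin{equation}\label{dimW}
\dim_\Q W_\psi^\pm=r,\qquad\text{where }2r=[\Q(\zeta):\Q].
\end{equation}

\subsection{Global heights}
For $\delta\in\hat\Delta$, let $\langle\;,\;\rangle_\delta$ be the canonical height pairing of \cite{MT} on $A(M)$, attached to the character $\ell=\ell_\delta\circ\mathrm N_{M/K_\delta}$. We recall that
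\[
\langle P,Q\rangle_\delta=\sum_v\lambda_v(e)
\]
for any $e\in\cB(M)$ above $(P,Q)$, where $\lambda_v$ is the canonical $\ell_v$-splitting at the finite place $v$. If $v\nmid\cP$, then $\lambda_v$ takes values in $\Q\cdot\ell_v(M_v^\times)$. If $v\mid\cP$ and $P,Q$ lie in the kernel of reduction at $v$, then $\lambda_v(e)=\ell_v(e/s(P,Q))$, computed in $M_v$.

The pairing is symmetric, and enlarging $M$ multiplies it by the degree. By functoriality,
\begin{equation}\label{equiv}
\langle\sigma P,\sigma Q\rangle_\delta=(\delta\varepsilon)(\sigma)\,\langle P,Q\rangle_\delta,\qquad\sigma\in\Gal(M/F).
\end{equation}

\begin{lemma}\label{global}
For $P,Q\in A(M)\otimes\Q$ we have
\[
\langle P,Q\rangle_\delta\equiv\sum_{\sigma\in\Gal(M/F)}(\delta\varepsilon)(\sigma)\,b(\sigma P,\sigma Q)\pmod\LL .
\]
\end{lemma}

\begin{proof}
We may assume that $P$ and $Q$ are points in the kernel of reduction at every $v\mid\cP$. By Lemma \ref{ell}, the terms $\lambda_v(e)$ with $v\nmid\cP$ lie in $\LL$. For $v\mid\cP$, the same lemma gives
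\[
\ell_v(z)\equiv\sum_\sigma(\delta\varepsilon)(\sigma)\log_p(\sigma z)\pmod\LL,\qquad z\in M_v^\times.
\]
Here $\sigma$ runs over the elements of $\Gal(M/F)$ that induce $v$ when viewed as embeddings $M\rightarrow\bar\Q_p$. Such a $\sigma$ maps $e/s(P,Q)$ to $\sigma e/s(\sigma P,\sigma Q)$, because $s$ is defined over $F_\cP$. Now sum over $v\mid\cP$.
\end{proof}

By \eqref{equiv}, $W_\psi$ and $W_{\psi'}$ are orthogonal under $\langle\;,\;\rangle_\delta$ unless $\delta=\psi\psi'$. We write
\[
\psi\perp\psi'\quad\text{if}\quad\langle W_\psi,W_{\psi'}\rangle_{\psi\psi'}=0 .
\]
This relation is symmetric. It depends on $n$, but not on the choice of an admissible field $F'$ through which $\psi$ and $\psi'$ factor.

\begin{theorem}\label{row}
For each $\psi\in\hat\Delta$ there are at most $12$ characters $\psi'\in\hat\Delta$ with $\psi\perp\psi'$.
\end{theorem}

\begin{proof}
Let $Z$ be the set of such characters. Take $\psi'\in Z$, $P\in W_\psi^+$ and $Q\in W_{\psi'}^-$, and put $\delta=\psi\psi'$. The term $(\delta\varepsilon)(\sigma)\,b(\sigma P,\sigma Q)$ does not change if we replace $\sigma$ by $\sigma\tau$, or by $\sigma\rho$ with $\rho\in\Delta$. So Lemma \ref{global}, divided by $2d$, gives
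\begin{equation}\label{key}
\sum_{i\bmod p^n}b(\zeta^iP,\zeta^iQ)=0 .
\end{equation}
The character $\delta$ no longer appears. Therefore \eqref{key} holds for all $P\in W_\psi^+$ and all $Q$ in the direct sum
\[
W=\bigoplus_{\psi'\in Z}W_{\psi'}^-,
\]
which has dimension $r\cdot\#Z$ by \eqref{dimW}.

The powers of $\zeta$ span $\Q(\zeta)$. Hence the tensor $\sum_i\zeta^i\otimes\zeta^i\in\Q(\zeta)\otimes_\Q\Q(\zeta)$ is a positive definite form on the dual of $\Q(\zeta)$. It can thus be written as $\sum_{j=1}^{2r}\alpha_j\otimes\beta_j$, for two bases $(\alpha_j)$ and $(\beta_j)$ of $\Q(\zeta)$. Put
\[
Y=\{(\alpha_jP)_j:\ P\in W_\psi^+\},\qquad X=\{(\beta_jQ)_j:\ Q\in W\}.
\]
By \eqref{key}, Theorem \ref{trans} applies with $g=2r$ and $a=r$. It provides a non-zero element $\beta=\sum_jm_j\beta_j$ of $\Q(\zeta)$ with
\[
\dim_\Q\beta W\leq\frac{2\cdot2r\cdot3r}{r}=12r .
\]
Multiplication by $\beta$ is injective on the $\Q(\zeta)$-vector space $\bigoplus_{\psi'}W_{\psi'}$. We conclude that $r\cdot\#Z\leq12r$.
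\end{proof}

\subsection{The regulator}
Let $\chi$ be a character of $\cG_1$ of order $p^n$. Choose generators $P_\psi$ and $P_\psi^*$ of the $\chi^{-1}$-part and of the $\chi$-part of $W_\psi\otimes\bar\Q_p$. Put
\begin{equation}\label{reg}
c(\psi,\psi')=\frac{\langle P_\psi,P^*_{\psi'}\rangle_{\psi\psi'}}{\ell_{\psi\psi'}(g_{\psi\psi'})},\qquad
\Reg(\chi)=\det\big(c(\psi,\psi')\,T_{\psi\psi'}\big)_{\psi,\psi'\in\hat\Delta}.
\end{equation}
Thus $\Reg(\chi)$ is the determinant of the pairing $\sum_\delta\ell_\delta(g_\delta)^{-1}\langle\;,\;\rangle_\delta\,T_\delta$ between the $\chi^{-1}$-part and the $\chi$-part of $A(M)\otimes\bar\Q_p$.

\begin{lemma}\label{entries}
We have $c(\psi,\psi')=0$ if and only if $\psi\perp\psi'$. Moreover $c(\psi,\psi)=0$.
\end{lemma}

\begin{proof}
After rescaling, $\langle\;,\;\rangle_{\psi\psi'}$ is a $\gamma$-invariant $\Q_p$-valued pairing between $W_\psi\otimes\Q_p$ and $W_{\psi'}\otimes\Q_p$. Both are simple $\Q_p[\gamma]$-modules, because $\Phi_{p^n}$ is irreducible over $\Q_p$. So the pairing is zero or perfect. In the second case it pairs the $\chi^{-1}$-part perfectly with the $\chi$-part. This proves the first claim.

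For the second we may take $P_\psi^*=\tau P_\psi$. By \eqref{equiv} and symmetry,
\[
\langle P_\psi,\tau P_\psi\rangle_1=-\langle\tau P_\psi,P_\psi\rangle_1=-\langle P_\psi,\tau P_\psi\rangle_1 .\qedhere
\]
\end{proof}

In particular, $\Reg(\chi)$ is a form of degree $d$ in the variables $T_\delta$ with $\delta\neq1$.

\section{Selmer complexes and $p$-adic $L$-functions}\label{Sel}

Let $V=T_pA\otimes\Q_p$, and let
\[
\mathcal C=\widetilde{R\Gamma}_f(K',T_pA\otimes\Lambda)
\]
be Nekov\'a\v r's Selmer complex with Greenberg's local conditions \cite{Nek06}. It is a perfect complex of $\Lambda$-modules. Its cohomology group $\cX=H^2(\mathcal C)$ agrees, up to local terms, with the Pontryagin dual of the Selmer group of $A$ over the $\Z_p^d$-extension \cite[\S9.6]{Nek06}.

\begin{definition}
The algebraic $p$-adic $L$-function $\La(A/K')\in\Lambda$ is a generator of the characteristic ideal of $\cX$. It is $0$ if $\cX$ is not a torsion module.
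\end{definition}

Let $n$ be good, let $\chi$ be a character of $\cG_1$ of order $p^n$, and put $L=\Q_p(\chi)$. The representations $V\otimes\chi^{\pm1}$ have no global invariants, and no local cohomology at places not dividing $p$. At a place above $p$, let $V^-$ be the unramified quotient of $V$. Then $V^-\otimes\chi^{\pm1}$ has no local invariants. Above $\cP$ this holds because $\chi$ is ramified, and at the other places it holds because the unit root is not a root of unity. Under these conditions we have the following results of Nekov\'a\v r.

\begin{itemize}
\item[(a)] (Control and duality, \cite[\S\S8.10, 9.6, 9.7]{Nek06}.) The complex $\mathcal C\otimes^{\mathbf L}_{\Lambda,\chi}L$ has cohomology only in degrees $1$ and $2$. These groups are the Bloch--Kato Selmer group $H^1_f(K',V\otimes\chi)$ and the dual of $H^1_f(K',V\otimes\chi^{-1})$.

\item[(b)] (Heights, \cite[\S\S11.1, 11.3, 11.4]{Nek06} and \cite[\S7]{Nek93}.) Deform $\chi$ to $\chi\cdot(1+\eta\,\ell_\delta/\ell_\delta(g_\delta))$ over $L[\eta]/(\eta^2)$. The resulting Bockstein map from degree $1$ to degree $2$ defines a pairing between these two Selmer groups. On the classes of points it equals $\ell_\delta(g_\delta)^{-1}\langle\;,\;\rangle_\delta$, up to a non-zero constant independent of $\delta$.
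\end{itemize}

If the reduction at $\cP$ is multiplicative, the various normalizations of the height differ by terms coming from the Tate periods. These terms have no $\chi$-component, since $\chi$ is ramified above $\cP$. By Theorem \ref{CVN}, the two Selmer groups in (a) have dimension $d$. Over $\bar\Q_p$ they have the bases $(P_\psi)$ and $(P^*_\psi)$.

\begin{proposition}\label{leading}
We have $\La(A/K')\in\cJ^d$. If $n$ is good and $\chi$ has order $p^n$, then
\[
\nabla^d\La(A/K')(\chi)=u_\chi\cdot\Reg(\chi)
\]
for some $u_\chi\in\bar\Q_p^\times$.
\end{proposition}

\begin{proof}
Let $R$ be the localization of $\Lambda$ at the kernel of $\chi$. It is a regular local ring with residue field $L$. By (a), a minimal free resolution of $\mathcal C\otimes R$ has the form
\[
R^d\stackrel{\mathsf M}{\longrightarrow}R^d,
\]
placed in degrees $1$ and $2$. Hence $\cX\otimes R$ is the cokernel of $\mathsf M$, and $\La(A/K')$ equals $\det\mathsf M$ up to a unit of $R$.

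Letting $\chi$ vary, we see that the finitely generated $\Z_p[[T_1]]$-module $\cX/\cJ\cX$ has fibres of dimension $d$ at infinitely many primes of height one. So it has rank $d$. The cokernel of $\mathsf M$ modulo $\cJ$ therefore has rank $d$ over the domain $R/\cJ R$. This forces $\mathsf M\equiv0$ modulo $\cJ R$, and we can write
\begin{equation}\label{matrix}
\mathsf M=\sum_{\delta\neq1}T_\delta\,\mathsf M_\delta,\qquad\mathsf M_\delta\in\mathrm M_d(R).
\end{equation}
In particular $\La(A/K')\in\cJ^dR\cap\Lambda$. This intersection is $\cJ^d$, because each $\cJ^i/\cJ^{i+1}$ is free over $\Lambda/\cJ$.

For $\delta\neq1$, the deformation in (b) sends $T_\delta$ to $\eta$ and the other generators of $\cJ$ to $0$. So its Bockstein map is $\mathsf M_\delta(\chi)$. By \eqref{matrix}, the form $\nabla^d\La(A/K')(\chi)$ is a non-zero multiple of $\det\big(\sum_{\delta\neq1}T_\delta\mathsf M_\delta(\chi)\big)$. By (b) and Lemma \ref{entries}, this is a non-zero multiple of $\Reg(\chi)$.
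\end{proof}

\section{Exceptional zeros along the Heegner line}

\begin{theorem}\label{main}
Suppose that Assumption \ref{hyp} holds.
\begin{itemize}
\item[(i)] If $F'/F$ is admissible of degree $d\geq128$, then $\La(A/K')\in\cJ^d\setminus\cJ^{d+1}$.
\item[(ii)] Let $F_1/F$ be admissible. Among the admissible fields $F'\supset F_1$ with $[F':F_1]=2$, the same conclusion holds for all but at most $11\,[F_1:F]$.
\end{itemize}
Whenever the conclusion holds, $\Reg(\chi)\neq0$ for all but finitely many finite order characters $\chi$ on the Heegner line.
\end{theorem}

\begin{proof}
By Proposition \ref{leading}, the conclusion holds for $F'$ as soon as $\Reg(\chi)\neq0$ for one character $\chi$ of order $p^n$ with $n$ good. In that case $\nabla^d\La(A/K')\neq0$, and the last assertion follows from the same proposition.

(i) Choose any good $n$. By Lemma \ref{entries}, the set of zeros of the matrix $c(\psi,\psi')$ is symmetric and contains the diagonal. By Theorem \ref{row}, each row has at most $11$ further zeros. Lemma \ref{comb} shows that $\Reg(\chi)\neq0$.

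(ii) Let $\hat\Delta_1$ be the character group of $\Gal(F_1/F)$, and put $t=11[F_1:F]+1$. Suppose that the conclusion fails for $t$ distinct fields $F'_1,\dots,F'_t$. For each $i$ choose a character $\delta_i\notin\hat\Delta_1$ of $\Gal(F'_i/F)$. These characters are distinct. The compositum $F''$ of the $F'_i$ is admissible. Choose $n$ good for $F''$ and for each $F_i'$.

The regulator of $F'_i$ vanishes at the characters of order $p^n$. In \eqref{reg} set $T_{\delta_i}=1$ and all other variables equal to $0$. We obtain $\prod_\psi c(\psi,\psi\delta_i)=0$. Since $\perp$ is symmetric, there is $\psi_i\in\hat\Delta_1$ with $\psi_i\perp\psi_i\delta_i$. Some $\psi\in\hat\Delta_1$ equals $\psi_i$ for at least $12$ indices $i$. We also have $\psi\perp\psi$. This gives $13$ distinct characters $\psi'$ with $\psi\perp\psi'$, which contradicts Theorem \ref{row} for $F''$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
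Choose integers $t_\delta$, for $\delta\neq1$, at which the form $\nabla^d\La(A/K')$ takes a non-zero value in $\Z_p[[T_1]]$. Consider the $\Z_p$-extension cut out by $\sum_{\delta\neq1}t_\delta\ell_\delta/\ell_\delta(g_\delta)$. Its heights, divided by the degree, give a pairing on $A(K'_\infty)\otimes\Q_p$. This space is the orthogonal sum, over $n\geq0$, of the finite-dimensional subspaces on which $\cG_1$ acts through characters of order $p^n$. By Proposition \ref{leading}, all but finitely many of them are non-degenerate.
\end{proof}

\begin{remark}\label{cyc}
One may adjoin the cyclotomic variable to $\Lambda$ and to $\cJ$. Proposition \ref{leading} holds with the same proof, and the new regulator restricts to $\Reg(\chi)$ when that variable is $0$. Hence Theorem \ref{main} holds for the $\Z_p^{d+1}$-extension too. For $F=\Q$ and $d=1$, which we do not reach, this statement would be the height conjecture of \cite{MR}.
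\end{remark}

Finally, suppose that $d=2$ and that $\cP$ is inert in $F'$. Then $\cG\simeq\Z_p^2$ is the group attached in \cite{Mol} to $K'$ and the prime above $\cP$. The pair $(A/F',K')$ is in the definite case. Let $\Ld(A/K')$ be its analytic $p$-adic $L$-function, scaled to lie in $\Lambda$. It interpolates square roots of central values. Here $\cJ$ is generated by a single variable $T_\delta$.

\begin{corollary}\label{cor2}
In this situation $T_\delta$ divides $\Ld(A/K')$. For all but at most $11$ fields $F'$, the following hold.
\begin{itemize}
\item[(i)] The localization of $\cX$ at $\cJ$ is isomorphic to $(\Lambda_\cJ/T_\delta)^2$.
\item[(ii)] If $\Ld(A/K')^2$ divides $\La(A/K')$ in $\Lambda_\cJ$, then the zero of $\Ld(A/K')$ along the Heegner line is simple.
\end{itemize}
\end{corollary}

\begin{proof}
By \eqref{artin} and the interpolation property, $\Ld(A/K')$ vanishes at infinitely many characters of $\cG_1$. So it lies in $\cJ$. Now let $F'$ be any field for which the conclusion of Theorem \ref{main} holds. By \eqref{matrix} we have $\mathsf M=T_\delta\mathsf M_\delta$, and $\mathsf M_\delta$ is invertible over $\Lambda_\cJ$ because $\det\mathsf M$ has valuation $2$ there. Both claims follow.
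\end{proof}

The divisibility assumed in (ii) is part of the anticyclotomic main conjecture. See \cite{Wan} for results in that direction.

\section{Appendix 1: Algebraic points on the canonical subgroup}

We prove Theorem \ref{trans} by Schneider's method in several variables. Let $G\subset\PP^N$ be a connected commutative algebraic group of dimension $k$ over a number field, embedded as in \cite{Ser}. Let $\gamma_1,\dots,\gamma_l\in G(\bar\Q)$ generate a group $\Gamma$. For an integer $S\geq1$ put
\[
\Gamma(S)=\{s_1\gamma_1+\dots+s_l\gamma_l:\ 0\leq s_i\leq S\}.
\]
We use two standard facts.

\begin{itemize}
\item[(H)] (Serre \cite{Ser}.) There is a constant $c_0$ such that all points of $\Gamma(S)$ have absolute logarithmic height at most $c_0S^2$.

\item[(Z)] (Philippon \cite[Th\'eor\`eme 2.1]{Phi}.) There is a constant $c_G$ with the following property. Suppose that a form of degree $D$ vanishes on $\Gamma(kS)$ but not identically on $G$. Then $G$ has a connected algebraic subgroup $H\neq G$ such that the image of $\Gamma(S)$ in $G/H$ has at most $c_GD^{\dim G/H}$ elements.
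\end{itemize}

\begin{proof}[Proof of Theorem \ref{trans}]
Choose bases $y^{(1)},\dots,y^{(a)}$ of $Y$ and $x^{(1)},\dots,x^{(l)}$ of $X$ consisting of points whose coordinates lie in the kernel of reduction. Let $G$ be the extension of $A^g$ by $\G_m^a$ with class $(y^{(1)},\dots,y^{(a)})$. It has dimension $k=g+a$. The canonical trivialization gives an analytic homomorphism
\[
\varphi:\hat A^g\longrightarrow G,\qquad\varphi(x)=\Big(\bigotimes_{j=1}^gs(y^{(i)}_j,x_j)\Big)_{1\leq i\leq a},
\]
which lifts the inclusion of $\hat A^g$ in $A^g$. The hypothesis on $b$ says exactly that the points $\gamma_i=\varphi(x^{(i)})$ are algebraic.

Choose coordinates on $\PP^N$ such that the origin of $G$ is $(1:0:\dots:0)$. Let $M_0$ be a number field over which all these data are defined, and let $L_0$ be its closure in $\bar\Q_p$. Near the origin, the affine coordinates of $\varphi$ are convergent power series over $L_0$, without constant term, in the parameters $t=(t_1,\dots,t_g)$ of $\hat A^g$. After a substitution $t=p^cz$ with $c$ large, they become series
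\[
f_1,\dots,f_N\in\cO_{L_0}[[z_1,\dots,z_g]].
\]
Replace the $x^{(i)}$ by suitable multiples. Then every point of $\Gamma$ has a parameter $z\in(p\cO_{L_0})^g$.

\emph{The auxiliary polynomial.} There is $c_1>0$ such that, for every $D\geq1$, at least $c_1D^k$ monomials of degree $D$ are linearly independent on $G$. Fix an integer $c_2$ with
\begin{equation}\label{c2}
c_2\log p>[M_0:\Q]\,(N+1+c_0k^2).
\end{equation}
Let $S$ be a large integer, let $D$ be the least integer with
\[
c_1D^a>c_2^{g+1}\,[L_0:\Q_p]\,(\log p)\,S^{2g},
\]
and put $U=c_2DS^2$. Then $D\leq c_3S^{2g/a}$, with $c_3$ independent of $S$.

Consider the linear combinations of our monomials with integer coefficients in $[0,\exp(DS^2)]$. There are at least $\exp(c_1D^{k+1}S^2)$ of them. To each combination $\Phi$ attach the coefficients of total degree less than $U$ of the series $\Phi(1,f_1,\dots,f_N)$, reduced modulo $p^U$. These data take at most $p^{[L_0:\Q_p]U^{g+1}}$ values, and by the choice of $D$ this is less than $\exp(c_1D^{k+1}S^2)$. So two combinations have the same data. Their difference is a form $\Phi$ of degree $D$, not identically zero on $G$, with integer coefficients bounded by $\exp(DS^2)$, such that
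\begin{equation}\label{small}
|\Phi(1,f_1(z),\dots,f_N(z))|_p\leq p^{-U}\qquad\text{for all }z\in(p\cO_{L_0})^g.
\end{equation}

\emph{Vanishing.} Let $\xi\in M_0$ be the value in \eqref{small} at a point of $\Gamma(kS)$. By (H), its height is at most
\[
N\log(D+1)+DS^2+c_0k^2DS^2\leq(N+1+c_0k^2)\,DS^2 .
\]
If $\xi\neq0$, the product formula gives
\[
\log|\xi|_p\geq-[M_0:\Q](N+1+c_0k^2)\,DS^2 .
\]
This contradicts \eqref{c2} and \eqref{small}. Hence $\Phi$ vanishes on $\Gamma(kS)$.

\emph{The obstructing subgroup.} Let $H\neq G$ be given by (Z), and let $\lambda$ be the rank of the image of $\Gamma$ in $G/H$. Then
\[
S^\lambda\leq c_GD^k\leq c_Gc_3^k\,S^{2gk/a}.
\]
If $\lambda>2gk/a$, then $\lambda\geq(2gk+1)/a$, which is impossible once $S>(c_Gc_3^k)^a$. For such an $S$ we therefore have $\lambda\leq2g(g+a)/a$.

We claim that $H$ does not surject onto $A^g$. Otherwise $G/H$ would be a non-trivial quotient of $\G_m^a$, so some non-trivial character $(n_1,\dots,n_a)$ of $\G_m^a$ would extend to $G$. The extension with class $\sum_in_iy^{(i)}$ would then split. This is impossible, since the $y^{(i)}$ are independent.

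Thus some non-zero homomorphism $A^g\rightarrow A$ kills the image of $H$. As $A$ has no complex multiplication, it has the form $x\mapsto\sum_jm_jx_j$ with $m_j\in\Z$. The composite map $G\rightarrow A$ factors through $G/H$. So the image of $X$ has dimension at most $\lambda$, and the theorem follows.
\end{proof}

\section{Appendix 2: A determinant with few zero entries}

\begin{lemma}\label{comb}
Let $\Omega$ be an elementary abelian $2$-group of order $d\geq128$, and let $c(\psi,\psi')$, for $\psi,\psi'\in\Omega$, be elements of a field. Assume that $c(\psi,\psi')=0$ implies $c(\psi',\psi)=0$, and that each row has at most $11$ zeros off the diagonal. Then
\[
\det\big(c(\psi,\psi')\,T_{\psi\psi'}\big)_{\psi,\psi'\in\Omega}
\]
is a non-zero polynomial in the indeterminates $T_\delta$, $\delta\in\Omega$.
\end{lemma}

\begin{proof}
Call a pair $\{\psi,\psi'\}$ of distinct elements \emph{bad} if $c(\psi,\psi')=0$, and call $\psi\psi'$ its \emph{direction}. There are at most $11d/2$ bad pairs and there are $d-1$ directions. Since $11d/2<6(d-1)$, some direction $\delta\neq1$ has at most $5$ bad pairs. Let $B$ be their union, so that $\#B\leq10$.

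Each element of $B$ lies in at most $10$ bad pairs of direction different from $\delta$. Since $d>102$, there is $\delta'\notin\{1,\delta\}$ such that $\{\psi,\psi\delta'\}$ is not bad for any $\psi\in B$.

Set all indeterminates other than $T_\delta$ and $T_{\delta'}$ equal to $0$. The matrix becomes block diagonal, with one block for each coset $C$ of $\{1,\delta,\delta',\delta\delta'\}$. In the determinant of that block, the coefficients of $T_\delta^4$ and $T_{\delta'}^4$ are
\[
\prod_{\psi\in C}c(\psi,\psi\delta)\qquad\text{and}\qquad\prod_{\psi\in C}c(\psi,\psi\delta').
\]
If $C$ does not meet $B$, the first product is non-zero. Otherwise $C\cap B$ contains a pair $\{\psi,\psi\delta\}$. The two pairs of direction $\delta'$ in $C$ are $\{\psi,\psi\delta'\}$ and $\{\psi\delta,\psi\delta\delta'\}$. Neither is bad, so the second product is non-zero. Hence every block has non-zero determinant, and so does the matrix.
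\end{proof}

\begin{thebibliography}{99}

\bibitem{AH} A. Agboola and B. Howard, \emph{Anticyclotomic Iwasawa theory of CM elliptic curves}, with an appendix by K. Rubin, Ann. Inst. Fourier 56 (2006).

\bibitem{BDGP} K. Barr\'e-Sirieix, G. Diaz, F. Gramain and G. Philibert, \emph{Une preuve de la conjecture de Mahler--Manin}, Invent. Math. 124 (1996).

\bibitem{BG} F. Bergunde and L. Gehrmann, \emph{Leading terms of anticyclotomic Stickelberger elements and $p$-adic periods}, Trans. Amer. Math. Soc. 370 (2018).

\bibitem{BD95} M. Bertolini and H. Darmon, \emph{Derived $p$-adic heights}, Amer. J. Math. 117 (1995).

\bibitem{BD96} M. Bertolini and H. Darmon, \emph{Heegner points on Mumford--Tate curves}, Invent. Math. 126 (1996).

\bibitem{BD99} M. Bertolini and H. Darmon, \emph{$p$-adic periods, $p$-adic $L$-functions, and the $p$-adic uniformization of Shimura curves}, Duke Math. J. 98 (1999).

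\bibitem{Ber} D. Bertrand, \emph{Valeurs de fonctions th\^eta et hauteurs $p$-adiques}, S\'eminaire de Th\'eorie des Nombres, Paris 1980--81, Progr. Math. 22, Birkh\"auser, 1982.

\bibitem{BuD} A. Burungale and D. Disegni, \emph{On the non-vanishing of $p$-adic heights on CM abelian varieties, and the arithmetic of Katz $p$-adic $L$-functions}, Ann. Inst. Fourier 70 (2020).

\bibitem{BSW} A. Burungale, C. Skinner and X. Wan, \emph{A refined non-vanishing of the $p$-adic logarithm of a rational point on an abelian variety}, arXiv:2603.20886.

\bibitem{Cas} F. Castella, \emph{On the exceptional specializations of big Heegner points}, J. Inst. Math. Jussieu 17 (2018).

\bibitem{CV} C. Cornut and V. Vatsal, \emph{Nontriviality of Rankin--Selberg $L$-functions and CM points}, in $L$-functions and Galois representations, London Math. Soc. Lecture Note Ser. 320, 2007.

\bibitem{Dis} D. Disegni, \emph{The $p$-adic Gross--Zagier formula on Shimura curves}, Compos. Math. 153 (2017).

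\bibitem{GS} R. Greenberg and G. Stevens, \emph{$p$-adic $L$-functions and $p$-adic periods of modular forms}, Invent. Math. 111 (1993).

\bibitem{How} B. Howard, \emph{The Iwasawa theoretic Gross--Zagier theorem}, Compos. Math. 141 (2005).

\bibitem{KL} D. Kundu and A. Lei, \emph{Mazur's growth number conjecture in the rank one case}, arXiv:2504.10761.

\bibitem{MR} B. Mazur and K. Rubin, \emph{Elliptic curves and class field theory}, Proceedings of the ICM, Beijing 2002, Vol. II.

\bibitem{MT} B. Mazur and J. Tate, \emph{Canonical height pairings via biextensions}, in Arithmetic and geometry I, Progr. Math. 35, Birkh\"auser, 1983.

\bibitem{Mol} S. Molina, \emph{Anticyclotomic $p$-adic $L$-functions and the exceptional zero phenomenon}, Trans. Amer. Math. Soc. 372 (2019).

\bibitem{Nek93} J. Nekov\'a\v r, \emph{On $p$-adic height pairings}, S\'eminaire de Th\'eorie des Nombres, Paris 1990--91, Progr. Math. 108, Birkh\"auser, 1993.

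\bibitem{Nek06} J. Nekov\'a\v r, \emph{Selmer complexes}, Ast\'erisque 310 (2006).

\bibitem{Nek07} J. Nekov\'a\v r, \emph{The Euler system method for CM points on Shimura curves}, in $L$-functions and Galois representations, London Math. Soc. Lecture Note Ser. 320, 2007.

\bibitem{Phi} P. Philippon, \emph{Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs}, Bull. Soc. Math. France 114 (1986).

\bibitem{Sch} P. Schneider, \emph{$p$-adic height pairings II}, Invent. Math. 79 (1985).

\bibitem{Ser} J.-P. Serre, \emph{Quelques propri\'et\'es des groupes alg\'ebriques commutatifs}, Appendix II in Ast\'erisque 69--70 (1979).

\bibitem{Spi} M. Spie{\ss}, \emph{On special zeros of $p$-adic $L$-functions of Hilbert modular forms}, Invent. Math. 196 (2014).

\bibitem{Wal} M. Waldschmidt, \emph{On the transcendence method of Gel'fond and Schneider in several variables}, in New advances in transcendence theory, Cambridge Univ. Press, 1988.

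\bibitem{Wan} X. Wan, \emph{The Iwasawa main conjecture for Hilbert modular forms}, Forum Math. Sigma 3 (2015).

\end{thebibliography}

\end{document}
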